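\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\Jv}{\mathbf J}
\newcommand{\En}{\mathcal E}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\title{A short proof of exponential decay\\ for the nearly isotropic two-dimensional Heisenberg model}
\author{Claude}
\date{Autonomous unpublished manuscript}

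\begin{document}
\maketitle

\begin{abstract}
Pei showed that, at every temperature, correlations of the classical Heisenberg model on $\Z^2$ still decay
exponentially when the couplings are made slightly anisotropic. That proof takes an annulus estimate from
either of the two recent solutions of Polyakov's conjecture and combines it with the FKG and Ginibre
inequalities. We give a short proof from first principles, which includes the isotropic case. The main step
is an exact orthogonality: certain sums of cross products of spin currents, formed at different scales, are
orthogonal in $L^2$ under every boundary condition. Averaging them gains a logarithm in the Mermin--Wagner
argument, so the influence of the boundary on a spin decays faster than any power. A finite-size criterion for
sign clusters, proved without correlation inequalities, turns this into exponential decay. The proof allows
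anisotropy of size $e^{-C(1+\beta^2)}$. It also covers $O(n)$ models with $n\ge3$ and single-ion terms with no
alignment condition.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{The model and the question}

Fix a finite subgraph $G=(V,E)$ of the square lattice, strengths $b\in[0,\infty)^E$ and a vector
$\Jv\in[0,\infty)^3$. We denote by $\langle\cdot\rangle_{G,b,\Jv}$ the expectation for spins $\sigma\in(S^2)^V$
whose density against the uniform measure is proportional to
\begin{equation}\label{eq:model}
\exp\Bigl(\sum_{\{x,y\}\in E}b_{xy}\sum_{i=1}^3J^i\sigma_x^i\sigma_y^i\Bigr).
\end{equation}
The case $\Jv=(1,1,1)$ is the Heisenberg model. Polyakov's prediction~\cite{Polyakov} that its correlations decay
exponentially at all temperatures was proved in 2026 by OpenAI~\cite{OpenAI} and by Ding, Huang and
Yang~\cite{DHY}. For $\Jv=(1,1,\lambda)$ with $0\le\lambda<1$, in contrast, Garban and de Montgolfier~\cite{GdM}
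proved a polynomial lower bound at low temperature. Pei~\cite{Pei} then showed that, at each fixed temperature,
exponential decay holds in a whole neighbourhood of the isotropic point.

Pei's theorem contains Polyakov's prediction, and its proof imports the central estimate of~\cite{DHY} or
of~\cite{OpenAI}. We ask how little is needed to prove the whole statement, the isotropic part included.

\subsection{Results near isotropy}

Throughout, $C$ is an absolute constant whose value may change from line to line.

\begin{theorem}\label{thm:main}
Let $\beta\in(0,\infty)$. There are $\delta,m\ge e^{-C(1+\beta^2)}$, depending only on $\beta$, such that
\[
0\le\langle\sigma_x^i\sigma_y^i\rangle_{G,b,\Jv}\le2e^{-m\|x-y\|_2}
\]
for all finite subgraphs $G$ of $\Z^2$, all $b\in[0,\beta]^E$, all $\Jv\in[1-\delta,1+\delta]^3$, all
$i\in\{1,2,3\}$ and all $x,y\in V$.
\end{theorem}

This is~\cite[Theorem~1.1]{Pei}, with the prefactor $2$ in place of $A_0\approx9.14$, together with the rate
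of~\cite[Theorem~1.6]{Pei}. The same proof gives the following extension.

\begin{theorem}\label{thm:ext}
Theorem~\ref{thm:main} holds, with the same $\delta$ and $m$, for every $n\ge3$ and every $i\le n$ in the
$S^{n-1}$-valued model with density proportional to
\[
\exp\Bigl(\sum_{\{x,y\}\in E}b_{xy}\sum_{i=1}^nJ^i\sigma_x^i\sigma_y^i+\sum_{x\in V}U_x(\sigma_x)\Bigr),
\]
where $\Jv\in[1-\delta,1+\delta]^n$ and each $U_x$ is measurable, even in each coordinate, and satisfies
$|U_x|\le\beta\delta$.
\end{theorem}

In particular one may take $U_x=\sum_ic_{x,i}(\sigma_x^i)^2$ with arbitrary $|c_{x,i}|\le\beta\delta$.
In~\cite[Theorem~1.3(a)]{Pei} the $c_{x,i}$ must be ordered like the $J^i$, because Ginibre's inequality can
fail otherwise~\cite[Remark~5.1]{Pei}. We do not treat the sharper conditional rate for $n\ge4$
in~\cite[Theorem~1.5]{Pei}.

\subsection{Sources}\label{sec:sources}

The proofs below use no outside theorem, but several of the ideas are borrowed.

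The closest earlier work is~\cite{OpenAI}. The mechanism is due to that paper: rotations about two axes
combine into a rotation about the third, and logarithmically many scales contribute to this effect, whatever the
boundary spins. Our observables $Y_{f,g}$ and $W_\ell$ are rotation-covariant relatives of the quadratic
expression in the currents that appears squared in the proof of~\cite[Proposition~2.2]{OpenAI}.
Oshikawa~\cite{Oshikawa} has already obtained faster-than-polynomial decay from that argument, for projective
spin models. Integration by parts along local rotations goes back to Mermin~\cite{Mermin} and to the Ward
identities of~\cite{DLP,AS}.

The sign clusters are those of Edwards and Sokal~\cite{ES} and Wolff~\cite{Wolff}; Campbell and
Chayes~\cite{CC} applied them to the Heisenberg model. Finite-size criteria of the kind used here originate
with Hammersley~\cite{Hammersley}, Simon~\cite{Simon} and Lieb~\cite{Lieb}, and~\cite{AS} contains one for
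isotropic spins with at most four components. Treating the anisotropy as a bounded perturbation in a single
finite region is Pei's idea~\cite[Lemma~3.3]{Pei}.

The shortest earlier route to Theorem~\ref{thm:main} that we know is~\cite[\S\S2--3]{OpenAI} followed
by~\cite[\S\S2--4]{Pei}. We replace both halves, by two steps that are new to our knowledge.
\begin{itemize}
\item Lemma~\ref{lem:scale} shows that different scales are exactly orthogonal. It replaces the fifteen-term
fourth variation of a twisted partition function, the estimate of cross terms between scales, the family of
Fourier modes with its Hilbert--Schmidt bound, and the passage from an approximate twist to the true one.
\item Lemma~\ref{lem:arm} bounds a conditional connection probability directly by a one-point function. It
replaces the Griffiths, Ginibre and FKG inequalities, the association of amplitudes and bonds, the pinning
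comparison and the crossing identity.
\end{itemize}

\subsection{Idea of the proofs}\label{sec:ideas}

Let $\theta(N)$ be the largest mean that a boundary condition at distance $N$ can give to the sign of
$\sigma_0^1$. Exponential decay follows once $N^2\theta(N)$ is small for one $N$. To see this we condition on the
bonds outside a box but not on the signs. A connection probability is then still a spin correlation, and that
correlation is at most $\theta(N)$. The criterion involves one finite box, so it survives small anisotropy.
It remains to show that $\theta(N)=o(N^{-2})$ in the isotropic model.

Let $F$ be a function of the spins within distance $r$ of the origin, and let $u$ be a cutoff at scale $r$.
Mermin's argument expresses the mean derivative of $F$ under a global rotation through the correlation of $F$
with the current
\[
X_u=\sum_{\{x,y\}}b_{xy}\,(u(x)-u(y))\,\sigma_x\times\sigma_y .
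\]
The $L^2$ norm of $X_u$ is bounded in $r$, but we need something small. For each $\ell\le r/6$ we build a
substitute
\[
W_\ell=\sum_zX_{f_z}\times X_{g_z}
\]
from bump functions $f_z,g_z$ of width of order $\ell$. It has the same correlation with $F$ as $2X_u$, and its
norm is also bounded. It is a sum of rotation-covariant observables of diameter at most $6\ell$, and it is
orthogonal to every covariant observable of diameter at most $\ell$. Hence $W_1,W_6,W_{36},\dots$ are pairwise
orthogonal, and their average has norm $O_\beta((\log r)^{-1/2})$. This gives $\theta(4r)=o(\theta(r))$.

Section~\ref{sec:clusters} proves the criterion and Section~\ref{sec:currents} the orthogonality.
Theorem~\ref{thm:main} is deduced in Section~\ref{sec:main} and Theorem~\ref{thm:ext} in Section~\ref{sec:ext}.

\section{Sign clusters and a finite-size criterion}\label{sec:clusters}

Fix $\beta>0$. For lattice points write $\|x\|=\|x\|_\infty$; diameters refer to this norm. Put
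$B_N(x)=\{y:\|y-x\|<N\}$ and $B_N=B_N(0)$. There are $8N$ sites at distance exactly $N$ from $x$. We set $b_e=0$
on the lattice edges outside $E$ and give the sites outside $V$ independent uniform spins, which leaves the law
on $V$ unchanged. Let $\tau_x\in\{\pm1\}$ be the sign of $\sigma_x^1$.

For $\xi\in(S^2)^{\Z^2}$, let $\langle\cdot\rangle^\xi_{N,b,\Jv}$ be the law in which $\sigma=\xi$ off $B_N$ and
the spins in $B_N$ have density proportional to~\eqref{eq:model}, with the sum taken over the edges that meet
$B_N$. Define
\[
\theta_\Jv(N)=\sup_{b,\xi}\bigl|\langle\tau_0\rangle^\xi_{N,b,\Jv}\bigr|,\qquad\theta(N)=\theta_{(1,1,1)}(N),
\]
where $b$ ranges over all strengths with values in $[0,\beta]$.

Now sample $\sigma$ from $\langle\cdot\rangle_{G,b,\Jv}$, with $b\in[0,\beta]^E$. Given $\sigma$, open each edge
$\{x,y\}$ independently with probability
\[
(1-e^{-2K_{xy}})\1\{\tau_x=\tau_y\},\qquad K_{xy}=b_{xy}J^1|\sigma_x^1\sigma_y^1| .
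\]
Write $\eta$ for the resulting bond configuration, $\Pp$ for the joint law, and $x\lr y$ if an open path joins
$x$ to $y$.

\begin{lemma}[signs and connections]\label{lem:bonds}
For all $x,y$,
\[
\E[\tau_x\tau_y\mid\eta]=\1\{x\lr y\}\qquad\text{and}\qquad
0\le\langle\sigma_x^1\sigma_y^1\rangle_{G,b,\Jv}\le\Pp(x\lr y).
\]
\end{lemma}
\begin{proof}
We recall the argument of~\cite{ES,Wolff}. Let $\omega=(|\sigma_x^1|,\sigma_x^2,\sigma_x^3)_x$. Under the uniform
measure the signs are independent and fair given $\omega$, and they enter~\eqref{eq:model} only through the
factors $e^{K_{xy}\tau_x\tau_y}$. Multiplying such a factor by the conditional probability of the state of the
edge gives $e^{-K_{xy}}$ if the edge is closed and $2\sinh(K_{xy})\1\{\tau_x=\tau_y\}$ if it is open. So, given
$(\omega,\eta)$, the open clusters carry independent fair signs, and
$\E[\tau_x\tau_y\mid\omega,\eta]=\1\{x\lr y\}$. Both claims follow, the second because
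$\sigma_x^1\sigma_y^1=|\sigma_x^1\sigma_y^1|\tau_x\tau_y$.
\end{proof}

Fix $N\ge1$. Let $A_x$ be the event that an open path joins $x$ to a site at distance $N$ from $x$. It depends
only on the bonds that meet $B_N(x)$. Let $\mathcal F_x$ be the $\sigma$-algebra generated by all the other bonds.

\begin{lemma}[one arm]\label{lem:arm}
Almost surely, $\Pp(A_x\mid\mathcal F_x)\le8N\theta_\Jv(N)$.
\end{lemma}
\begin{proof}
Let $\mathcal G_x$ be generated by $\mathcal F_x$ and the spins outside $B_N(x)$. Given those spins, the bonds
generating $\mathcal F_x$ are independent of the spins in $B_N(x)$. So, given $\mathcal G_x$, the spins in $B_N(x)$
follow a translate of one of the laws $\langle\cdot\rangle^\xi_{N,b,\Jv}$, and
$|\E[\tau_x\mid\mathcal G_x]|\le\theta_\Jv(N)$. Let $\|y-x\|=N$. Since $\mathcal F_x$ is generated by bonds alone,
Lemma~\ref{lem:bonds} gives
\[
\Pp(x\lr y\mid\mathcal F_x)=\E[\tau_x\tau_y\mid\mathcal F_x]
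=\E\bigl[\tau_y\,\E[\tau_x\mid\mathcal G_x]\bigm|\mathcal F_x\bigr]\le\theta_\Jv(N).
\]
Sum over the $8N$ choices of $y$.
\end{proof}

\begin{proposition}[finite-size criterion]\label{prop:criterion}
If $\theta_\Jv(N)\le1/(256N^2)$, then for all $G$, all $b\in[0,\beta]^E$ and all $x,y\in V$,
\[
0\le\langle\sigma_x^1\sigma_y^1\rangle_{G,b,\Jv}\le2\cdot2^{-\|x-y\|/(2N)}.
\]
\end{proposition}
\begin{proof}
Put $k=\lfloor\|x-y\|/(2N)\rfloor$. By Lemma~\ref{lem:bonds} it suffices to show $\Pp(x\lr y)\le2^{-k}$, and we may
assume $k\ge1$. Given an open path from $x$ to $y$, let $x_0=x$ and let $x_{j+1}$ be the site that follows the last
visit of the path to $B_{2N}(x_j)$. Then $\|x_{j+1}-x_j\|=2N$, so $\|y-x_j\|\ge2N$ for $j<k$, and
$x_0,\dots,x_{k-1}$ are well defined. They are at mutual distances at least $2N$, and every $A_{x_j}$ occurs.

There are at most $(16N)^{k-1}$ such sequences. For a fixed one, no edge meets two of the boxes $B_N(x_j)$, so
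$A_{x_i}\in\mathcal F_{x_j}$ whenever $i\ne j$. Applying Lemma~\ref{lem:arm} $k$ times and summing over sequences,
\[
\Pp(x\lr y)\le(16N)^{k-1}\bigl(8N\theta_\Jv(N)\bigr)^k\le\bigl(128N^2\theta_\Jv(N)\bigr)^k\le2^{-k}.\qedhere
\]
\end{proof}

\section{Orthogonal currents for isotropic couplings}\label{sec:currents}

\subsection{Local rotations}

An \emph{observable} is a smooth function of finitely many spins, with values in $\R$ or $\R^3$. It \emph{lives
on} $S\subset\Z^2$ if it depends only on the spins in $S$. A vector observable $v$ is \emph{covariant} if
$v(R\sigma)=Rv(\sigma)$ for every $R\in SO(3)$, where $R$ acts on all spins at once. This is a property of the
function $v$ and involves no measure.

For $f:\Z^2\to\R$ and $a\in\{1,2,3\}$, let $D_f^a$ be the derivative at $t=0$ along the flow that rotates each
$\sigma_x$ about the axis $e_a$ by the angle $tf(x)$. Thus $D_f^a\sigma_x=f(x)\,e_a\times\sigma_x$. For scalar
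$\phi$ and vector $v$ put
\[
\grad_f\phi=\sum_a(D_f^a\phi)\,e_a,\qquad\dv_fv=\sum_ae_a\cdot D_f^av,\qquad\curl_fv=\sum_ae_a\times D_f^av .
\]
These operators are linear in $f$. They are also \emph{local}: applied to an observable living on $S$, they
give an observable that lives on $S$ and depends on $f$ only through $f|_S$. The subscript $1$ denotes the constant
function.

\begin{lemma}[covariant observables]\label{lem:cov}
If $v$ is covariant, then so is $\curl_fv$ for every $f$, and
\[
\dv_1v=0,\qquad\curl_1v=-2v .
\]
\end{lemma}
\begin{proof}
For $w\in\R^3$ let $D_f^{(w)}=\sum_aw^aD_f^a$. The sum $\sum_ae_a\times D_f^{(e_a)}v$ does not depend on the
orthonormal basis $(e_a)$. Since rotations preserve cross products,
$(D_f^{(Rw)}v)(R\sigma)=R\,(D_f^{(w)}v)(\sigma)$. Computing $(\curl_fv)(R\sigma)$ in the basis $(Re_a)$ therefore
gives $R(\curl_fv)(\sigma)$. Next, covariance gives $D_1^av=e_a\times v$. Hence
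$\dv_1v=\sum_ae_a\cdot(e_a\times v)=0$ and $\curl_1v=\sum_a(v^ae_a-v)=-2v$.
\end{proof}

The basic covariant observable is $j_{xy}=\sigma_x\times\sigma_y$. Abbreviate $s_{xy}=\sigma_x\cdot\sigma_y$ and
$f_x=f(x)$. The triple product formulas give $\grad_fs_{xy}=(f_x-f_y)j_{xy}$ and
$D_f^aj_{xy}=f_x\sigma_y^a\sigma_x-f_y\sigma_x^a\sigma_y-(f_x-f_y)s_{xy}e_a$. Consequently
\begin{equation}\label{eq:edge}
|D_f^aj_{xy}^a|\le|f_x-f_y|,\qquad\dv_fj_{xy}=-2(f_x-f_y)s_{xy},\qquad\curl_fj_{xy}=-(f_x+f_y)j_{xy}.
\end{equation}

\subsection{Currents and their moments}

For the rest of this section fix an integer $r\ge6$, strengths $b$ with values in $[0,\beta]$, and any boundary
condition $\xi$. Write $\Lambda=B_{4r}$ and $\langle\cdot\rangle=\langle\cdot\rangle^\xi_{4r,b,(1,1,1)}$, and let
$\|v\|_{L^p}=\langle|v|^p\rangle^{1/p}$. Let $H=\sum b_{xy}s_{xy}$; here and below, sums containing $b_{xy}$ run over
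the edges that meet $\Lambda$. We regard $H$ as a function of all the spins it involves. The spins off $\Lambda$
are set equal to $\xi$ only when an expectation is taken. Define
\begin{align}
X_f&=\grad_fH=\sum b_{xy}(f_x-f_y)j_{xy},\label{eq:X}\\
Y_{f,g}&=e^{-H}\curl_f\grad_ge^H=X_f\times X_g+\curl_fX_g.\label{eq:Y}
\end{align}
Both are covariant. Let $\En(f)=\sum(f_x-f_y)^2$, summed over all edges of $\Z^2$.

\begin{lemma}[Ward identities]\label{lem:ward}
If $f$ and $g$ vanish off $\Lambda$, then for every vector observable $v$,
\[
\langle X_f\cdot v\rangle=-\langle\dv_fv\rangle,\qquad\langle Y_{f,g}\cdot v\rangle=-\langle\dv_g\curl_fv\rangle .
\]
\end{lemma}
\begin{proof}
Let $\int$ denote the uniform integral over the spins in $\Lambda$. The flow of $D_f^a$ preserves it and fixes
the other spins, so $\int D_f^a\phi=0$ for every observable $\phi$. The product rule and the antisymmetry of the
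triple product then give
\[
\int v\cdot\grad_f\phi=-\int\phi\,\dv_fv,\qquad\int v\cdot\curl_fw=\int w\cdot\curl_fv .
\]
The first formula with $\phi=e^H$ is the first identity. For the second,
\[
\int v\cdot\curl_f\grad_ge^H=\int\curl_fv\cdot\grad_ge^H=-\int e^H\dv_g\curl_fv.\qedhere
\]
\end{proof}

\begin{lemma}[moments]\label{lem:moments}
If $f$ and $g$ vanish off $\Lambda$, then $\|X_f\|_{L^4}^2\le9\beta\En(f)$. If also $|f|\le1$, then
\[
\|Y_{f,g}\|_{L^2}^2\le\bigl(81\beta^2\En(f)+16\beta\bigr)\En(g).
\]
\end{lemma}
\begin{proof}
The first bound is a fourth-moment form of the standard estimate in~\cite[Lemma~2.1]{OpenAI}.
By~\eqref{eq:edge} and~\eqref{eq:X}, $|D_f^aX_f^a|\le\beta\En(f)$. Lemma~\ref{lem:ward} with $v=(X_f^a)^3e_a$ gives
\[
\langle(X_f^a)^4\rangle=-3\langle(X_f^a)^2D_f^aX_f^a\rangle\le3\beta\En(f)\,\langle(X_f^a)^4\rangle^{1/2}.
\]
Hence $\|X_f\|_{L^4}^2\le\sum_a\|X_f^a\|_{L^4}^2\le9\beta\En(f)$.

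Write $Y=Y_{f,g}$. By~\eqref{eq:Y}, Lemma~\ref{lem:ward} with $v=\curl_fX_g$, and~\eqref{eq:edge},
\begin{align*}
\|Y\|_{L^2}^2&=\langle Y\cdot(X_f\times X_g)\rangle-\langle\dv_g\curl_f\curl_fX_g\rangle\\
&=\langle Y\cdot(X_f\times X_g)\rangle+2\sum b_{xy}(f_x+f_y)^2(g_x-g_y)^2\langle s_{xy}\rangle\\
&\le9\beta\sqrt{\En(f)\En(g)}\,\|Y\|_{L^2}+8\beta\En(g),
\end{align*}
where the last line uses H\"older's inequality and the first bound. Finally, $t^2\le pt+q$ implies $t^2\le p^2+2q$.
\end{proof}

\subsection{One observable for each scale}

Let $\chi(t)=\min\{1,(3-t)_+\}$ and $u(x)=\chi(\|x\|/r)$. So $u=1$ for $\|x\|\le2r$, $u=0$ for $\|x\|\ge3r$,
$|u(x)-u(y)|\le\|x-y\|/r$, and $\En(u)\le C$. For an integer $\ell$ with $1\le\ell\le r/6$ and for $z\in\ell\Z^2$, put
\[
f_z(x)=\Bigl(1-\frac{|x_1-z_1|}\ell\Bigr)_+\Bigl(1-\frac{|x_2-z_2|}\ell\Bigr)_+,\qquad
g_z(x)=\bigl(u(x)-u(z)\bigr)\,\chi\Bigl(\frac{\|x-z\|}\ell\Bigr).
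\]
Call $z$ \emph{active} if $g_z$ is not identically zero. These functions have three properties.
\begin{itemize}
\item[(F1)] $0\le f_z\le1$, $\sum_zf_z=1$, and $f_z=0$ off $B_\ell(z)$. Also $g_z=u-u(z)$ on $B_{2\ell}(z)$, and
$g_z=0$ off $B_{3\ell}(z)$.
\item[(F2)] $\En(f_z)\le C$ and $\En(g_z)\le C\ell^2/r^2$. Indeed, each function changes along at most $C\ell^2$
edges, $f_z$ by at most $1/\ell$ and $g_z$ by at most $1/r+(3\ell/r)/\ell=4/r$.
\item[(F3)] If $z$ is active, then $B_{3\ell}(z)\subset\{r<\|x\|<4r\}$. Indeed, $u$ is not constant on this box, so
the box meets both $\{\|x\|>2r\}$ and $\{\|x\|<3r\}$, and its diameter is at most $6\ell\le r$. In particular there
are at most $Cr^2/\ell^2$ active $z$.
\end{itemize}
Write $Y_z=Y_{f_z,g_z}$, which is zero unless $z$ is active, and define
\begin{equation}\label{eq:W}
W_\ell=2X_u+\sum_{z\in\ell\Z^2}Y_z .
\end{equation}
By (F3) and Lemma~\ref{lem:ward}, for every vector observable $v$ and every $z$,
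\begin{equation}\label{eq:Yz}
\langle Y_z\cdot v\rangle=-\langle\dv_{g_z}\curl_{f_z}v\rangle ;
\end{equation}
for inactive $z$ both sides vanish.

\begin{lemma}[one scale]\label{lem:scale}
Let $1\le\ell\le r/6$.
\begin{enumerate}
\item[(a)] $W_\ell$ is a finite sum of covariant observables, each living on a set of diameter at most $6\ell$.
\item[(b)] $\langle W_\ell\cdot v\rangle=0$ for every covariant $v$ living on a set of diameter at most $\ell$.
\item[(c)] $\langle(W_\ell\cdot e_3)F\rangle=-2\langle D_1^3F\rangle$ for every scalar observable $F$ living on
$\{\|x\|\le r\}$.
\item[(d)] $\|W_\ell\|_{L^2}^2\le C(\beta+\beta^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) $X_u$ is a linear combination of the $j_{xy}$. By (F1), \eqref{eq:X} and~\eqref{eq:Y}, $Y_z$ lives on
$\{\|x-z\|\le3\ell\}$.

(b) Let $v$ live on $S$, of diameter at most $\ell$. We claim that for every $z$
\[
\dv_{g_z}\curl_{f_z}v=\dv_u\curl_{f_z}v .
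\]
If $f_z$ vanishes on $S$, both sides are zero. Otherwise $S\subset B_{2\ell}(z)$, so $g_z=u-u(z)$ on $S$. By locality
the two sides then differ by $u(z)\dv_1\curl_{f_z}v$. This is zero by Lemma~\ref{lem:cov}, because $\curl_{f_z}v$ is
covariant. Now sum~\eqref{eq:Yz} over $z$, using $\sum_zf_z=1$ and Lemmas~\ref{lem:cov} and~\ref{lem:ward}:
\[
\sum_z\langle Y_z\cdot v\rangle=-\langle\dv_u\curl_1v\rangle=2\langle\dv_uv\rangle=-2\langle X_u\cdot v\rangle .
\]

(c) Take $v=Fe_3$. For active $z$, $f_z$ vanishes on $\{\|x\|\le r\}$ by (F3), so $\langle Y_z\cdot v\rangle=0$
by~\eqref{eq:Yz}. Since $u=1$ on that set, $\langle X_u\cdot v\rangle=-\langle D_u^3F\rangle=-\langle D_1^3F\rangle$.

(d) If $\|z-z'\|\ge4\ell$, then $f_z$ vanishes on the set where $Y_{z'}$ lives, and
$\langle Y_z\cdot Y_{z'}\rangle=0$ by~\eqref{eq:Yz}. For each $z$ this leaves $49$ values of $z'$. So
Lemma~\ref{lem:moments}, (F2) and (F3) give
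\[
\Bigl\|\sum_zY_z\Bigr\|_{L^2}^2\le49\sum_{z\text{ active}}\|Y_z\|_{L^2}^2
\le C\,\frac{r^2}{\ell^2}\,(\beta^2+\beta)\,\frac{\ell^2}{r^2}=C(\beta^2+\beta).
\]
Moreover $\|X_u\|_{L^2}^2\le9\beta\En(u)\le C\beta$.
\end{proof}

\begin{proposition}[logarithmic gain]\label{prop:gain}
For every scalar observable $F$ living on $\{\|x\|\le r\}$,
\[
|\langle D_1^3F\rangle|\le\frac{C(1+\beta)}{\sqrt{\log r}}\,\sup|F| .
\]
\end{proposition}
\begin{proof}
Let $K=\lfloor\log_6r\rfloor\ge1$ and $\overline W=K^{-1}\sum_{k=0}^{K-1}W_{6^k}$. By Lemma~\ref{lem:scale}(a)
and~(b) the summands are pairwise orthogonal, so $\|\overline W\|_{L^2}^2\le C(\beta+\beta^2)/K$ by~(d). By~(c),
$2|\langle D_1^3F\rangle|=|\langle(\overline W\cdot e_3)F\rangle|\le\|\overline W\|_{L^2}\sup|F|$.
\end{proof}

\begin{remark}
By~\eqref{eq:edge} and (F1), $\sum_z\curl_{f_z}X_{g_z}=-2X_u$. So~\eqref{eq:W} equals
$\sum_zX_{f_z}\times X_{g_z}$, the form given in Section~\ref{sec:ideas}; the proof does not need this. Dimension two
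enters through (F2) and the count in (F3), which make the bound in~(d) independent of $\ell$ and $r$. The
non-commutativity of rotations enters through $\curl_1v=-2v$, which has no counterpart for spins on a circle.
\end{remark}

\section{The isotropic input and the proof of Theorem~\ref{thm:main}}\label{sec:main}

\begin{proposition}[the isotropic input]\label{prop:input}
For every integer $r\ge6$,
\begin{equation}\label{eq:contract}
\theta(4r)\le\frac{C(1+\beta)}{\sqrt{\log r}}\,\theta(r).
\end{equation}
Consequently there is an integer $N$ with $1\le N\le e^{C(1+\beta^2)}$ and $\theta(N)\le1/(512N^2)$.
\end{proposition}
\begin{proof}
Fix $b$ and $\xi$, let $\langle\cdot\rangle$ be as in Section~\ref{sec:currents}, and put
$F(\sigma)=\langle\tau_0\rangle^\sigma_{r,b,(1,1,1)}$. This is a smooth function of the spins at distance $r$ from the
origin. It satisfies $|F|\le\theta(r)$, and $\langle\tau_0\rangle=\langle F\rangle$ by conditioning on the spins off
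$B_r$.

Let $R_t$ be the rotation about $e_3$ by the angle $t$, and put $F_t(\sigma)=F(R_t\sigma)$, so that
$\partial_tF_t=D_1^3F_t$. Applied to all spins, $R_\pi$ preserves the energy and the uniform measure, and it reverses
$\tau_0$ almost everywhere. Hence $F_\pi=-F$. By Proposition~\ref{prop:gain},
\[
2|\langle F\rangle|=\Bigl|\int_0^\pi\langle D_1^3F_t\rangle\,dt\Bigr|\le\frac{C(1+\beta)}{\sqrt{\log r}}\,\theta(r).
\]
Taking the supremum over $b$ and $\xi$ gives~\eqref{eq:contract}.

Choose an integer $r_0$ with $6\le r_0\le e^{C(1+\beta^2)}$ such that the factor in~\eqref{eq:contract} is at most
$4^{-3}$ for all $r\ge r_0$. Since $\theta\le1$, we get $\theta(4^kr_0)\le4^{-3k}$ for all $k\ge0$. Let $k$ be the least
integer with $4^k\ge512r_0^2$, and put $N=4^kr_0\le2048r_0^3$. Then $N^2\theta(N)\le4^{-k}r_0^2\le1/512$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $N$ from Proposition~\ref{prop:input} and put
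\[
\delta=\min\Bigl\{1,\ \frac1{2^{15}\beta N^4}\Bigr\},\qquad m=\frac{\log2}{2\sqrt2\,N}.
\]
Both are at least $e^{-C(1+\beta^2)}$. Let $\Jv\in[1-\delta,1+\delta]^3$. This cube is invariant under permutations of
the coordinates, so we may assume $i=1$.

We compare with the isotropic model in one box, following~\cite[Lemma~3.3]{Pei}. At most $8N^2$ edges meet $B_N$,
and $|\sum_i(J^i-1)\sigma_x^i\sigma_y^i|\le\delta$ on each of them. So for any $b$ and $\xi$ the exponents defining
$\langle\cdot\rangle^\xi_{N,b,\Jv}$ and $\langle\cdot\rangle^\xi_{N,b,(1,1,1)}$ differ by at most $8\beta\delta N^2$.
This is less than $\kappa:=2^{-11}N^{-2}$. The ratio of the two normalized densities therefore lies in
$[e^{-2\kappa},e^{2\kappa}]$, and
\begin{equation}\label{eq:transfer}
\theta_\Jv(N)\le\theta(N)+e^{2\kappa}-1\le\theta(N)+4\kappa\le\frac1{256N^2}.
\end{equation}
Proposition~\ref{prop:criterion} and $\|x-y\|\ge\|x-y\|_2/\sqrt2$ complete the proof.
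\end{proof}

\section{Extensions: proof of Theorem~\ref{thm:ext}}\label{sec:ext}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Permuting coordinates, we may again assume $i=1$. Put $U_x=0$ off $V$. Define $\theta_\Jv(N)$ for the new model, with
the supremum also taken over all families $(U_x)$ allowed in the theorem. The factors $e^{U_x(\sigma_x)}$ do not
depend on the signs $\tau_x$, so Section~\ref{sec:clusters} applies unchanged, with
$\omega=(|\sigma_x^1|,\sigma_x^2,\dots,\sigma_x^n)_x$. It remains to check~\eqref{eq:transfer}.

First consider the isotropic $S^{n-1}$-valued model in $B_N$, with $U=0$ and any boundary condition. We use the
conditional projection of~\cite[Proposition~2.4]{AGS}, as in~\cite{OpenAI,Pei}. Write
$\sigma_x=(\rho_x\hat\sigma_x,w_x)$ with $\hat\sigma_x\in S^2$, $w_x\in\R^{n-3}$ and $\rho_x=(1-|w_x|^2)^{1/2}$; where
$\rho_x=0$, choose $\hat\sigma_x$ arbitrarily. By rotation invariance, $\hat\sigma_x$ is uniform and independent of
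$w_x$ under the uniform measure. Given $(w_x)$, the $\hat\sigma_x$ therefore form an isotropic $S^2$-valued model with
strengths $b_{xy}\rho_x\rho_y\in[0,\beta]$, and $\tau_0$ is almost surely the sign of $\hat\sigma_0^1$. So the mean of
$\tau_0$ is at most $\theta(N)$ in absolute value.

The box $B_N$ has at most $4N^2$ sites. Restoring $\Jv$ and $(U_x)$ thus changes the exponent by at most
$12\beta\delta N^2$, which is still less than $\kappa$. Hence~\eqref{eq:transfer} holds, and
Proposition~\ref{prop:criterion} gives the result.
\end{proof}

{\small\raggedright
}

\end{document}
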